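\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\x}{\times}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\sh}[1]{\medskip\noindent\textbf{#1}\par\nobreak\smallskip\noindent}

\begin{document}

\title{Smoothing foliations on 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a continuous foliation of a closed three--manifold without invariant transverse measures is a limit of $C^\infty$ foliations, unless it is the unstable foliation of an Anosov flow or has an exceptional minimal set of a similar kind.
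\end{abstract}

\maketitle

\section{Introduction and statement of results}

Many basic theorems about foliations of 3--manifolds, including the approximation by contact structures due to Eliashberg and Thurston~\cite{ET}, were first proved for foliations of class at least $C^2$. Most constructions, however, involve an infinite process and produce foliations whose holonomy is merely continuous. This paper is about the gap between the two classes.

For foliations transverse to a Seifert fibration the gap does not affect existence. Eisenbud, Hirsch, Jankins, Neumann and Naimi~\cite{EHN,JN,Na} determined when there is such a foliation, and it can then be chosen smooth. Lisca and Mati\'c~\cite{LM} combined these smooth foliations with the Eliashberg--Thurston theorem and the adjunction inequalities to decide which Seifert fibrations admit a positive transverse contact structure. Gabai~\cite{Ga} constructed smooth taut foliations on irreducible atoroidal manifolds with positive first Betti number.

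On general rational homology spheres the available methods, such as those of Roberts~\cite{Ro} and Li~\cite{Li}, give no transverse regularity. The same is true of Massoni's converse to the Eliashberg--Thurston theorem, which applies to flows far more general than circle actions.

\begin{thm}[\cite{Ma1}, see also \cite{Ma2}]\label{t:quoted}
Let $\Phi$ be a nonsingular volume preserving flow on a closed oriented 3--manifold. If $\Phi$ is transverse to a positive and to a negative contact structure, then it is transverse to a foliation with continuous tangent plane field.
\end{thm}

Regularity along the leaves is not an issue. Calegari~\cite{Cal} showed that the leaves of any foliation can be made smooth by an isotopy. Kazez and Roberts~\cite{KR2} showed that this can be done with an arbitrarily small change of the tangent plane field, when that field is continuous. Moreover, Bowden~\cite{Bo} and Kazez and Roberts~\cite{KR1} extended the Eliashberg--Thurston theorem to such foliations. Transverse regularity is a real restriction: Brittenham, Naimi and Roberts~\cite{BNR} showed that on graph manifolds the continuous and the $C^2$ existence problems have different answers. We know of no earlier general criterion for a continuous foliation to be a limit of smooth ones.

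Throughout, $M$ is a closed, connected, oriented 3--manifold. Foliations are cooriented, have codimension one, and are of class $C^{\infty,0}$: the leaves are smooth, and their derivatives of all orders vary continuously in $M$. We call $\FF$ \emph{smoothable} if $T\FF$ is a uniform limit of tangent plane fields of $C^\infty$ foliations.

Suppose that $\FF$ has no holonomy invariant transverse measure. This is automatic for a taut foliation of a rational homology sphere. Then no leaf is compact, and by Candel's theorem~\cite{Can} the leaves carry hyperbolic metrics which vary continuously, together with their leafwise derivatives. A minimal set of $\FF$ is \emph{exceptional} if it is not all of $M$.

\begin{defi}
A minimal set is a \emph{funnel} if it carries a continuous unit vector field, tangent to the leaves, whose orbits in the universal cover of each leaf are the geodesics issuing from a single ideal point.
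\end{defi}

The fundamental group of a leaf of a funnel fixes an ideal point, so the leaf is a plane or an annulus. The models are the unstable foliation of a transitive Anosov flow and the unstable lamination of a pseudo--Anosov flow. Our main result says that funnels are the only possible obstruction to smoothing.

\begin{thm}\label{t:main}
Let $\FF$ be a foliation of $M$ without invariant transverse measures. Then at least one of the following holds:
\begin{enumerate}
\item[\rm (a)] $\FF$ is smoothable;
\item[\rm (b)] $M$ itself is a funnel, and a homeomorphism of $M$ takes $\FF$ to the weak unstable foliation of a transitive Anosov flow;
\item[\rm (c)] $\FF$ has an exceptional minimal set which is a funnel.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:minimal}
A minimal foliation $\FF$ of $M$ without invariant transverse measures is smoothable in each of the following cases: $M$ carries no Anosov flow; the Euler class of $T\FF$ is nonzero; some leaf is neither a plane nor an annulus.
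\end{cor}

\begin{cor}\label{c:flows}
Let $\Phi$ be a nonsingular volume preserving flow on a rational homology sphere. Suppose that $\Phi$ is transverse to a foliation, or to a positive and a negative contact structure. Then $\Phi$ is transverse either to a $C^\infty$ foliation or to a foliation containing a funnel.
\end{cor}

The cases of Theorem~\ref{t:main} are not mutually exclusive, since algebraic Anosov flows have smooth weak foliations. We do not determine which foliations in cases (b) and (c) are smoothable. Ghys' rigidity theorems~\cite{Gh} suggest that non--algebraic Anosov foliations are not. The closest result we know is the theorem of Mann and Wolff~\cite{MW} that every rigid action of a surface group on the circle is geometric. It singles out Anosov foliations among those transverse to a circle bundle, as Theorem~\ref{t:main} does on arbitrary 3--manifolds, but it does not address regularity.

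The proof has two parts. First, $\FF$ is smoothable as soon as all its leaves pass through a foliated product whose leaves have genus four. We smooth $\FF$ outside finitely many holes, move the holes into the product, and fill them there using commutators. Filling holes by commutators is an idea of Thurston~\cite{Th}, and pushing holonomy into a piece of leaf with topology is used by Li~\cite{Li}.

Second, we create such a product by cutting and regluing $\FF$ along a thin transverse wall. This succeeds if each side of the wall is joined to itself by a suitable path in a leaf. If no wall has this property, all walls are coherently oriented away from one ideal point in each leaf, and we obtain a funnel. The ends of our walls follow markers, as in Thurston's leaf pocket theorem~\cite{CD}. The set of directions used in Section~\ref{s:cyclic} is an invariant set of the kind studied in~\cite{MMV}, and the word ``funnel'' comes from~\cite{CF}.

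Section~\ref{s:packets} contains the smoothing argument and Section~\ref{s:walls} the regluing construction. Theorem~\ref{t:main} and its corollaries are proved in Section~\ref{s:proof}.

\section{Foliations with packets}\label{s:packets}

Fix a smooth flow $\Phi$ positively transverse to $\FF$. All transversals will be orbit segments of $\Phi$, with length measured by time.

Let $D\subset M$ be a connected surface transverse to $\Phi$, compact unless stated otherwise, and let $J$ be a compact interval. A \emph{family} over $D$ is a continuous function $f\colon D\x J\to\R$ which is strictly increasing in $t\in J$ and smooth in $x\in D$, with continuous $x$--derivatives. Suppose that $(x,t)\mapsto\Phi_{f(x,t)}(x)$ is injective and maps each $D\x\{t\}$ into a leaf. Then we call its image a \emph{flow box}, denote it by $D\x J$, and call $t$ the \emph{level}. A convex combination of families, with coefficients depending smoothly on $x$ alone, is again a family.

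\begin{defi}
A \emph{packet} is a flow box $S\x J$, where $S$ has genus four and one boundary component. A leaf \emph{enters} the packet if it meets $S\x\Int J$.
\end{defi}

\begin{prop}\label{p:smooth}
If $\FF$ has finitely many disjoint packets such that every leaf enters one of them, then $\FF$ is smoothable.
\end{prop}

Let $\GG_k$ be smooth foliations defined, for large $k$, on a fixed open set. We write $\GG_k\to\FF$ if the following holds near each point: $\GG_k$ is given by smooth families $f_k$ with $\del_tf_k>0$, such that $f_k\to f$ and $d_xf_k\to d_xf$ uniformly, where $f$ is a family for $\FF$. Then $T\GG_k\to T\FF$, and the holonomy along each fixed path converges. The condition is unaffected if $t$ is reparametrized by diffeomorphisms tending uniformly to the identity.

A sequence in $\Diff(J)$ is \emph{small} if it tends uniformly to the identity and its supports lie in a fixed compact subset of $\Int J$.

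\begin{lem}\label{l:extend}
Let $D\x J$ be a flow box, and let $A\subset D$ be a compact subsurface, possibly empty or disconnected. Let $\GG_k\to\FF$ be defined near $(D\x\del J)\cup(A\x J)$, with trivial holonomy near $D\x\del J$. Suppose that the holonomies of $\GG_k$ over $A$ extend to homomorphisms $\rho_k\colon\pi_1(D)\to\Diff(J)$ such that each sequence $\rho_k(\alpha)$ is small. Then, after shrinking its domain, $\GG_k$ extends over $D\x J$ with holonomy $\rho_k$, and still converges to $\FF$.
\end{lem}

\begin{proof}
Let $f$ be the family of the box. Near the top and the bottom, $\GG_k$ is given by families $f_k^+$ and $f_k^-$. Mollifying $f$ and adding $t/k$ gives smooth families $\tilde f_k$ converging to $f$. Since $f$ is strictly increasing, we can reparametrize them by diffeomorphisms tending to the identity so that $\tilde f_k\le f_k^+$ on a fixed range of levels near the top, and $\tilde f_k\ge f_k^-$ on a fixed range near the bottom. Interpolation across these ranges, with monotone cutoff functions of $t$, keeps the $t$--derivative positive. We obtain smooth families $f_k^0$ converging to $f$ and equal to $f_k^\pm$ near $\del J$.

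Let $E_k\to D$ be the flat $J$--bundle with holonomy $\rho_k$. We construct a fiberwise increasing function $E_k\to\R$, whose restrictions to the flat sections will define the leaves. Near $A$ use the function provided by $\GG_k$, parametrized so as to agree with $f_k^\pm$ near $\del J$. Cover the rest of $D$ by finitely many discs, and over each of them use $f_k^0$ in a flat trivialization. Average these functions with a fixed partition of unity on $D$.

The transition maps are small. Hence, in each trivialization, all the local functions agree near $\del J$ and converge to $f$ together with their $x$--derivatives. The same is true of their average.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:smooth}]
By compactness, every leaf still enters a packet after the packets are made slightly thinner. So we may assume that each packet lies in the interior of a larger flow box.

\sh{Smoothing outside finitely many holes}
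Choose finitely many small disjoint discs in leaves, outside the packets, which together with the packets cut all orbits of $\Phi$ into short segments. These discs, and the tops and bottoms of the packets, will be called \emph{plates}. Put their boundaries in general position with respect to $\Phi$.

The complement of the packets then splits into finitely many flow boxes over polygons, with tops and bottoms in the plates. The vertical sides of these boxes are tiled by rectangles whose horizontal edges lie in plates and whose interiors miss the plates. Subdivide the vertical edges of the rectangles at the points where they touch a plate.

Define $\GG_k$ near the packets and the plates by mollifying their families. Using Lemma~\ref{l:extend} with trivial holonomy, extend it first near the vertical edges and then near the rectangles. In the second extension, $A$ consists of two discs at the ends of the base of the rectangle.

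Now $\GG_k\to\FF$ is defined outside finitely many disjoint \emph{holes}. By a hole we mean a flow box $d\x J$ over a disc, with $\GG_k$ defined near its whole boundary. The holonomy $h_k$ of $\GG_k$ around $\del d$ is a small sequence.

\sh{Moving the holes}
Lemma~\ref{l:extend} allows two operations on a hole $d\x J$. Let $K\subset\Int J$ be a compact set containing the supports of the $h_k$.

(i) Suppose that the interiors of $J_1,\dots,J_n\subset J$ cover $K$. Then $h_k$ is a product of $n$ small sequences, the $j$--th supported in $\Int J_j$. Given disjoint discs $d_j\subset\Int d$, extend $\GG_k$ over the complement of the boxes $d_j\x J$, with these factors as holonomies. Then fill in the parts of $d_j\x J$ above and below $J_j$, where the holonomy is trivial. The hole has been replaced by the holes $d_j\x J_j$.

(ii) Suppose that a flow box $D\x J$ over a disc contains the hole $d\x J$ and meets no other hole. Forget $\GG_k$ inside it and apply (i) with $n=1$. This moves the hole to $d'\x J$, for any disc $d'\subset\Int D$.

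Consider a point of a hole at a level $t\in K$. Its leaf enters a packet. The leaf may also contain finitely many tops and bottoms of packets, but these have connected boundary, so a path can go around them. Hence an embedded arc in the leaf leads from the point into a packet, at an interior level, without meeting any packet earlier. The same holds for the parallel arcs at levels close to $t$, and these sweep out an embedded vertical strip.

By compactness, finitely many such strips cover $K$ with the interiors of their initial edges. Do this for every hole. After a small horizontal perturbation, no strip meets the initial or the final edge of another one; the strips may still cross each other. Use (i) to replace the holes by very thin holes around the initial edges. Then use (ii) to move these, one at a time, along their strips.

All holes now lie in the interiors of the packets, and $\GG_k$ has not changed near the tops and bottoms of the packets.

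\sh{Filling the packets}
Forget $\GG_k$ inside a packet $S\x J$. Its holonomy $h_k$ around $\del S$ is a small sequence. Choose $\delta_k\to0$ so slowly that $h_k$ moves points by much less than $\delta_k$. Then $h_k=h_k'h_k''$, where each factor is supported in a finite disjoint union of open intervals of length at most $\delta_k$.

Every compactly supported $C^\infty$ diffeomorphism of an open interval is a product of two commutators of such diffeomorphisms~\cite{BIP,Ts}. Applying this on each of the intervals, we write $h_k$ as a product of four commutators of small sequences. Since $S$ has genus four, these define homomorphisms $\rho_k$ as in Lemma~\ref{l:extend}, with $A$ a collar of $\del S$. Thus $\GG_k$ extends over all the packets, and $T\GG_k\to T\FF$ uniformly on $M$.
\end{proof}

\section{Sinks and walls}\label{s:walls}

From now on $\FF$ has no invariant transverse measure, its leaves carry Candel's metric, and $\La$ is a minimal set. Each leaf of $\La$ meets infinitely often every open transversal that meets $\La$, and the intersection points are $R$--dense in the leaf for some $R$. A compact subset of a leaf meets a compact transversal in a finite set.

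We also use two consequences of the compactness of $M$. First, the injectivity radius of the leaves is bounded below. So a leaf with finitely generated fundamental group has a compact convex core, and its essential loops of bounded length stay in a compact set. Second, there is $\ep_0>0$ with the following property. If a geodesic is pushed along $\Phi$ into another leaf, by a distance at most $\ep_0$ everywhere, then it becomes a quasi--geodesic with uniform constants.

\begin{defi}
A \emph{sink} of $\La$ is a simple closed geodesic $\ga$ in a leaf of $\La$ with the following property. On a transversal $[0,b]$ starting on $\ga$, in either direction, the holonomy $g$ of $\ga$ satisfies $g(u)<u$ for all $u\in(0,b]$, and $(0,b)$ meets $\La$.
\end{defi}

The first part of the next lemma is a version of Sacksteder's theorem~\cite{Sa}. We include a proof because no transverse regularity is available.

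\begin{lem}\label{l:sink}
Every minimal set $\La$ has a sink. If a leaf $L_0\subset\La$ has finitely generated fundamental group, then $\La$ has a sink outside $L_0$.
\end{lem}

\begin{proof}
Call a compact transversal \emph{good} if its endpoints lie in $\La$ and its interior meets $\La$. Suppose that no holonomy map sends a good transversal into its own interior. Choose good transversals $I_n$ shrinking to a point. For a bounded transversal $A$, let $N_n(A)$ be the maximal number of disjoint holonomy images of $I_n$ contained in $A$.

This number is finite. Otherwise the images would accumulate at a point of $\La$, and one of them could be carried into $\Int I_n$. Fix an open bounded transversal $A_0$ meeting $\La$. Then $N_n(A_0)\to\infty$. The function $N_n$ is holonomy invariant, and it is additive up to an error of one when an interval is cut in two. Any $A$ can be cut into finitely many intervals, each of which misses $\La$ or can be carried into $A_0$. Therefore the limit
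\[
\mu(A)=\lim\frac{N_n(A)}{N_n(A_0)}
\]
along a nonprincipal ultrafilter is finite, additive and invariant. For each $r$, a sufficiently short interval around any point misses $\La$ or has $r$ disjoint images in $A_0$, so its mass is at most $1/r$. Thus $\mu$ is a nonzero invariant transverse measure, a contradiction.

So some holonomy map sends a good transversal into its interior. The iterates of an endpoint converge to a fixed point in $\La$. The leaf $L'$ of this point contains a loop whose holonomy germ is nontrivial on $\La$. Since $\pi_1(L')$ is generated by conjugates of simple loops, some simple closed curve $c\subset L'$ has the same property.

Let $u\in\La$ be a point close to $c$ which is moved by the holonomy of $c$. Iterating this holonomy or its inverse, we move $u$ towards $c$ until it converges to a fixed point. The curve parallel to $c$ through that fixed point is simple, closed and essential, and its geodesic representative is a sink.

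For the second statement, assume for the moment that $L'\ne L_0$. Let $u$ tend to $c$. Either the curve just constructed is $c$ itself for some $u$, or we get infinitely many essential curves of bounded length at different levels. Only finitely many of the latter lie in $L_0$. In both cases there is a sink outside $L_0$.

It remains to find such a leaf $L'$, and we may assume that there is a sink $\ga\subset L_0$, with $b$ small. Some holonomy map $\kappa$ sends a neighborhood of $0$ into $(0,b)$. Take a small $b'\in\La\cap(0,b)$. For large $n$, the map $g^n\kappa$ sends $[0,b']$ into $(0,b')$. So it has a fixed point in $\La$ at which its germ is nontrivial on $\La$. The corresponding loop $w_n$ consists of a path of bounded length, followed by a uniform quasi--geodesic running $n$ times along $\ga$ at positive levels.

Suppose that $w_n\subset L_0$. If $w$ is an isometry of the hyperbolic plane with translation length bounded below, the midpoint of any segment $[x,wx]$ is within bounded distance of the axis of $w$. Therefore the quasi--geodesic contains a point which is within bounded distance of the convex core of $L_0$, and which is reached after a number of turns tending to infinity with $n$. The levels of these points are positive and tend to zero, although the points lie in a fixed compact subset of $L_0$. This is impossible, so $w_n$ lies in another leaf for large $n$.
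\end{proof}

The leaves meeting the interval $(0,b)$ of a sink form an open set. They are exactly the leaves whose closure contains $\La$. As $\La$ varies these open sets cover $M$, and each of them contains only one minimal set. Hence \emph{$\FF$ has finitely many minimal sets}.

Let $\ga$ be a sink of $\La$, with $b$ small. Starting from a point of $(g(b),b]$ and following $\ga$ forever, we obtain a proper ray in a leaf, which we call a \emph{spiral}. Spirals are pairwise disjoint uniform quasi--geodesics. In each leaf of $\La$ they form a locally finite family whose initial points are $R$--dense for some $R$.

\begin{defi}
A \emph{line} for $\ga$ is a smooth, properly embedded copy $m$ of $\R$ in a leaf of $\La$, disjoint from $\ga$, whose ends run along two distinct spirals.
\end{defi}

Fix a thin annular neighborhood $N_\ga$ of $\ga$ in its leaf $L$, and a slightly larger one $N_\ga'$. Choose a band $N\cong m\x[-1,1]$ around $m$, disjoint from $N'_\ga$, which lies over $N_\ga$ along the two ends. For every sufficiently short interval $J$ with $0\in\Int J$, the band is the level zero of a noncompact flow box
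\[
\Sigma=N\x J,
\]
which we call a \emph{wall}. It is embedded because the two ends stay over $N_\ga$, at levels in disjoint families of intervals $g^n(J_1)$ and $g^n(J_2)$.

The thickness of $\Sigma$ tends to zero along the ends, and it tends uniformly to zero as $J$ shrinks. The closure of $\Sigma$ is $\Sigma\cup N_\ga$. The \emph{sides} of the wall are $\del_\pm\Sigma=m\x\{\pm1\}\x J$. Each leaf meets $\Sigma$ in a locally finite union of bands. We always choose the endpoints of $J$ outside $L$.

\begin{defi}
A \emph{return} is an arc in a leaf which meets $\Sigma$ only at its endpoints, these being on the same side and at two different interior levels. A side \emph{has returns} if it has a return in every neighborhood of $\La$. The line $m$ is \emph{flexible} if there are arbitrarily thin walls over it such that both sides have returns.
\end{defi}

\sh{The comb}
The leaf $L$ meets $\Sigma$. Choose an embedded arc $q\subset L$ from a component $\ga'$ of $\del N_\ga'$ to a side of $\Sigma$, otherwise disjoint from $N_\ga'$ and from $\Sigma$. We use the notation $u$ and $g$ also for the transversal at the initial point of $q$ and the holonomy of $\ga'$.

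For small $u\ge0$, the arc parallel to $q$ starting at $u$ meets $\Sigma$ only at its endpoint, whose level we call $s(u)$. We call this arc the \emph{tooth} at $u$. Reversing the order of $J$ if necessary, we may assume that $s$ is increasing.

The path which starts at a small $u>0$ and runs along $\ga'$ misses $\Sigma$. It passes the initial points of the teeth at $u,g(u),g^2(u),\dots$, in this order, and all these teeth leave it on the same side. Two consecutive teeth and the path between them form a return. In particular, \emph{at least one side of every wall has returns}.

\begin{prop}\label{p:reglue}
If every minimal set of $\FF$ contains a flexible line, then $\FF$ is smoothable.
\end{prop}

\begin{proof}
We show that $T\FF$ is a limit of plane fields $T\FF'$, where $\FF'$ satisfies the hypothesis of Proposition~\ref{p:smooth}. Choose disjoint neighborhoods of the finitely many minimal sets. The following construction is carried out in each of them.

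Let $\Sigma=N\x J$ be a thin wall with returns on both sides, and let $f$ be its family. Let $h$ be a homeomorphism of $J$ equal to the identity near $\del J$. Let $\chi$ be a cutoff function of the coordinate in $[-1,1]$, equal to $0$ near $-1$ and to $1$ near $1$. Replace $f$ by
\[
f'(x,t)=(1-\chi(x))\,f(x,t)+\chi(x)\,f(x,h(t)).
\]
The new leaves agree with the old ones near the boundary of $\Sigma$. A leaf which crosses $\del_-\Sigma$ at level $t$ now crosses $\del_+\Sigma$ at level $h(t)$.

The functions $f$ and $f'$, and their $x$--derivatives, tend to zero along the ends of $N$. So the new leaves fit together with $N_\ga$ to form a $C^{\infty,0}$ foliation $\FF'$. As $J$ shrinks, with $N$ and $\chi$ fixed, the same quantities tend uniformly to zero. Hence $T\FF'\to T\FF$, whatever the choice of $h$.

We now choose $h$. Name the sides so that the teeth end on $\del_-\Sigma$, over a point $(p,-1)$ of $N$. Take a return on $\del_+\Sigma$. Sliding its endpoints along the wall and removing loops, we may assume that it is embedded and that both endpoints lie over $(p,1)$. The nearby parallel returns are disjoint. They join $t$ to $\tau(t)$ for all $t$ in an interval $T$, where $\tau$ is increasing and, after reversing the returns if necessary, $T<\tau(T)$.

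Choose $t_0<t_1<\dots<t_8$ in $\Int T$. Choose a small $u_0>0$ whose leaf of $\FF$ contains none of these nine returns. Let $T_i$ and $I$ be very short compact intervals around $t_i$ and $u_0$, and set
\[
\sigma_j=s\circ g^{16-j}\colon I\to J,\qquad j=0,\dots,16.
\]
Finally, let $Z=[s(0),s(u_1)]$, where $0<u_1<\min g^{16}(I)$. We have two increasing sequences of eighteen disjoint intervals in $\Int J$:
\begin{gather*}
Z<\sigma_0(I)<\dots<\sigma_7(I)<\sigma_8(I)<\sigma_9(I)<\dots<\sigma_{16}(I),\\
T_0<T_1<\dots<T_8<\tau(T_0)<\tau(T_1)<\dots<\tau(T_8).
\end{gather*}
Let $h$ map $Z$ into $\Int T_0$, and each of the other intervals of the first sequence onto the corresponding interval of the second, in such a way that
\begin{equation}\label{e:close}
h\sigma_{i-1}(u_0)=t_i,\qquad h\circ\sigma_{8+i}=\tau\circ h\circ\sigma_{i-1},\qquad i=1,\dots,8.
\end{equation}
These prescriptions preserve the order, so they extend to a homeomorphism of $J$ equal to the identity near $\del J$.

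For $u\in I$, consider the following graph in a leaf of $\FF'$. Its spine is the path which starts at $u$ and runs sixteen times along $\ga'$. Add the sixteen teeth ending at the levels $\sigma_j(u)$ with $j\ne8$, and prolong them across the wall. By~\eqref{e:close}, eight returns join their ends in pairs, and we add these as well.

Because $I$ and the $T_i$ are short, these graphs are embedded and pairwise disjoint. So they thicken to a flow box $S\x I$ of $\FF'$. The teeth leave the spine on one side, in the order of their levels. Thus $S$ is an orientable surface obtained from a disc by attaching eight bands, with feet in the cyclic order
\[
1,2,\dots,8,1,2,\dots,8.
\]
It has genus four and one boundary component, so $S\x I$ is a packet.

Suppose that a leaf of $\FF'$ runs along $\ga'$ at a small positive level. It eventually reaches a tooth which ends in $Z$. From there it crosses the wall into $\Int T_0$, follows a return to $\tau(\Int T_0)$, and crosses back to $\sigma_8(\Int I)$. The tooth ending there leads to the spine of $S\x\{u\}$ for some $u\in\Int I$. Hence the leaf enters the packet.

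Every leaf of $\FF'$ runs in this way along one of the curves $\ga'$. Indeed, a leaf which meets a wall crosses it, and can follow either side out along an end; one of the two sides faces $\ga'$ there. A leaf which meets no wall is a leaf of $\FF$. Its closure contains a minimal set, so it spirals onto the corresponding sink.

By Proposition~\ref{p:smooth}, $\FF'$ is smoothable. Therefore so is $\FF$.
\end{proof}

\section{The proof of Theorem~\ref{t:main}}\label{s:proof}

We look for a flexible line in a given minimal set $\La$.

\subsection{Leaves with non--cyclic fundamental group}

\begin{prop}\label{p:noncyclic}
If some leaf $L_0\subset\La$ is neither a plane nor an annulus, then $\La$ contains a flexible line.
\end{prop}

\begin{proof}
We first choose a sink $\ga$ and an unbounded component $W$ of $L_0\setminus\ga$ which has positive genus or contains at least three ends of $L_0$. If $\pi_1(L_0)$ is finitely generated, Lemma~\ref{l:sink} lets us take $\ga$ outside $L_0$, and $W=L_0$. Otherwise $L_0$ has infinite genus or infinitely many ends, and any sink will do.

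If $W$ has positive genus, let $P\subset W$ be a one--holed torus, and let $c_1=c_2$ be a nonseparating simple closed curve in $P$. Otherwise let $P\subset W$ be a pair of pants separating three ends, and let $c_1,c_2\subset\Int P$ be parallel to two of its boundary components.

Each component of $W\setminus P$ is unbounded and has compact frontier. It therefore contains arbitrarily large balls, and hence the initial points of infinitely many spirals. All but finitely many of these spirals miss the frontier. It follows that every properly embedded arc in $P$ extends to a line $m$ which meets $P$ only in that arc. Take $N_\ga'$ disjoint from $P$. Near $P$, a sufficiently thin wall over $m$ consists only of its part over the arc.

\sh{The case where some $c_i$ has trivial holonomy}
Choose an arc crossing $c_i$ exactly once. For a thin wall, the curves parallel to $c_i$ close up at all levels of $J$. Following them, and the sides of the wall, we can join each point of one side to the point at the same level on the other side without crossing the wall. The comb provides returns on one side, and we thus obtain returns on the other.

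\sh{The case where both $c_i$ have nontrivial holonomy}
Choose an arc disjoint from $c_1\cup c_2$ such that, in the complement of the arc, $c_1$ can be reached from one of its sides and $c_2$ from the other. Leave the wall at level $t$, go around $c_1$ and come back. For suitable $t$ arbitrarily close to $0$ we arrive at a different level, so this side has returns. The curve $c_2$ gives returns on the other side.
\end{proof}

\subsection{Planes and annuli}\label{s:cyclic}

Now suppose that all leaves of $\La$ are planes or annuli. Fix a sink $\ga_1$. Its leaf $L_1$ is an annulus with core $\ga_1$.

On $L_1\setminus\ga_1$ consider the unit vector field pointing directly away from $\ga_1$. Let $\Omega$ be the set of all limits, in the unit tangent bundle of $\FF$, of its values at points whose distance from $\ga_1$ in $L_1$ tends to infinity. The set $\Omega$ is closed, and it contains a vector at every point of $\La$.

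Suppose that $v\in\Omega$ is the limit of such vectors at points $x_n$. Identify the universal covers of the leaves, based at $x_n$ and at the limit point, with the hyperbolic plane by means of converging frames. Then the axis covering $\ga_1$ converges to the backward endpoint of $v$. This property persists when the base point is moved along a path in the leaf. Hence $\Omega$ contains all unit vectors of the universal cover of that leaf which have the same backward endpoint as $v$.

\begin{prop}\label{p:cyclic}
Either $\La$ contains a flexible line, or $\Omega$ contains exactly one vector $X(x)$ at each $x\in\La$. In the second case $X$ makes $\La$ a funnel.
\end{prop}

\begin{proof}
In the second case $X$ is continuous because $\Omega$ is closed. By the preceding remark, its orbits in the universal cover of a leaf are the geodesics with a common backward endpoint.

So suppose that $\Omega$ contains two vectors at a point of a leaf $L_0$. Let $\zeta_-\neq\zeta_+$ be their backward endpoints in the ideal boundary of the universal cover $\widetilde L_0$. By Lemma~\ref{l:sink} there is a sink $\ga$ outside $L_0$. We construct a line for $\ga$ having a lift which separates $\zeta_-$ from $\zeta_+$.

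Every neighborhood of an ideal point of $\widetilde L_0$ contains a lift of a spiral. Indeed, there are lifts whose initial points converge to the ideal point. If they all left the neighborhood, then, being uniform quasi--geodesics, they would all meet a fixed compact set. This contradicts local finiteness.

Suppose that one of the two points, say $\zeta_-$, is not fixed by a nontrivial deck transformation. Choose a half--plane around $\zeta_-$ which embeds in $L_0$ and whose closure misses $\zeta_+$. Inside it, join two spirals ending on opposite sides of $\zeta_-$. Otherwise $L_0$ is an annulus and $\zeta_\pm$ are the endpoints of its axis. In that case join two spirals lying in the two ends of the annulus.

In both cases we get a line $m$ with a quasi--geodesic lift $\widetilde m$ separating $\zeta_-$ from $\zeta_+$. Name the sides so that $\zeta_\pm$ lies on the side $\pm$. Let $\Sigma=N\x J$ be any thin wall over $m$, with the endpoints of $J$ outside $L_1$. We show that $\del_-\Sigma$ has returns; the argument for $\del_+\Sigma$ is the same.

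The vector at a point of $\widetilde m$ with backward endpoint $\zeta_-$ belongs to $\Omega$. Let $x_n\in L_1$ be corresponding points, as in the definition of $\Omega$. For large $n$ they lie in $\Sigma$, at levels tending to zero. Consider the band of $\Sigma$ through $x_n$, lifted to $\widetilde L_1$. It is uniformly close to $N$ along its whole length. By the local--to--global property of quasi--geodesics, these lifted bands are uniform quasi--geodesics, and their endpoints converge to those of $\widetilde m$. Meanwhile the axis of $\ga_1$ converges to $\zeta_-$. So for large $n$ we obtain a lifted band $e\subset\widetilde L_1$ such that the axis, together with its endpoints, lies on the negative side of $e$.

The deck transformation $\ga_1$ takes $e$ to a disjoint lifted band. Neither of the two lies on the positive side of the other. Otherwise $\ga_1$ or its inverse would map the positive half--plane of $e$ into itself, and would have a fixed point in its closure. Thus $e$ and $\ga_1e$ face each other with their negative sides.

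List the finitely many lifted bands met in going from $e$ to $\ga_1e$, namely these two and those separating them. The first turns its negative side forwards, and the last turns it backwards. Hence two consecutive bands of the list face each other with their negative sides. An arc joining them in the complement of all the lifted bands projects to a path in $L_1$ from $\del_-\Sigma$ to itself.

If its endpoints have different levels, this path gives a return contained in $\La$. Otherwise it closes up along the wall to an essential loop in $L_1$, because it joins different lifts of the same band. The holonomy of this loop is conjugate to a nonzero power of that of $\ga_1$, so it is nontrivial. Then arbitrarily close parallel paths give returns.
\end{proof}

\subsection{The Anosov flow}

\begin{prop}\label{p:anosov}
Suppose that $\La=M$ and that the second case of Proposition~\ref{p:cyclic} holds. Then a homeomorphism of $M$ takes $\FF$ to the weak unstable foliation of a transitive Anosov flow.
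\end{prop}

\begin{proof}
Motion along the geodesics tangent to $X$ defines a continuous nonsingular flow on $M$. We first prove that it does not expand transversals.

\smallskip
\emph{Claim. For every $\ep\in(0,\ep_0)$ there is $\delta>0$ such that, if a transversal through $x$ is shorter than $\delta$, then all its holonomy images along the forward orbit of $x$ are defined and shorter than $\ep$.}
\smallskip

If not, there are transversals $I_n$ through points $x_n\to x$, with lengths tending to zero, whose images first reach length $\ep$ at times $T_n$. Necessarily $T_n\to\infty$. By minimality and compactness, there is $R$ such that every transversal of length $\ep$ contains two distinct points of $L_1$ at distance at most $R$ from $\ga_1$ in $L_1$.

Pull back two such points from the image of $I_n$. We get two distinct points of $L_1\cap I_n$. Since $I_n$ shrinks to a point, they cannot both stay in a compact subset of $L_1$. After passing to a subsequence, one of them, say $x_n'$, has distance from $\ga_1$ tending to infinity.

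The path from $x_n'$ parallel to the orbit of $x_n$ is a uniform quasi--geodesic. It ends within distance $R$ of the axis of $\ga_1$, and on bounded time intervals it converges to the forward orbit of $x$. So the axis, seen from $x_n'$, converges to the forward endpoint of that orbit. This means that $-X(x)\in\Omega$, a contradiction. The claim is proved.

Next, suppose that the backward orbits of $x$ and $y$ stay very close, after reparametrization. Let $I$ be the short transversal from $x$ to the local leaf of $y$. Its holonomy images along the backward orbit of $x$ are very short, and hence so are its images over the $1$--neighborhood of that ray in the universal cover $\widetilde L$ of the leaf of $x$.

Every point of $\widetilde L$ lies on a forward orbit starting in this neighborhood. By the claim, $I$ extends to an immersed foliated product $\widetilde L\x I$ whose transversals are all shorter than a prescribed $\ep$. For small $\ep$ each sheet of the product is bi--Lipschitz to $\widetilde L$. So it is complete and covers the leaf containing it.

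If $I$ is not a point, some interior sheet covers $L_1$. Follow this sheet to $\ga_1$, and then run backwards around $\ga_1$ many times. The image of $I$ eventually contains the interval $[0,b]$ of the sink. This is impossible if $\ep$ is less than the length of that interval.

Hence $y$ lies in the local leaf of $x$. Conversely, nearby points of a local leaf have asymptotic backward orbits. If the forward orbits of $x$ and $y$ also stay close, then the two orbits are geodesics of $\widetilde L$ with the same endpoints, so they coincide. We have shown that the flow is expansive, and that its local weak unstable sets are pieces of leaves of $\FF$.

By~\cite{IM,Pa}, a nonsingular expansive flow on a closed 3--manifold has stable and unstable foliations, possibly with finitely many singular orbits having three or more prongs. Here the unstable foliation is $\FF$, so there are no singular orbits and the flow is a topological Anosov flow. It is transitive, because an attractor is a closed union of unstable leaves and $\FF$ is minimal. Finally, Shannon~\cite{Sh} proved that every transitive topological Anosov flow on a closed orientable 3--manifold is orbit equivalent to a smooth Anosov flow. An orbit equivalence preserves weak unstable leaves.
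\end{proof}

\subsection{The end of the proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If every minimal set contains a flexible line, then (a) holds by Proposition~\ref{p:reglue}. Otherwise, let $\La$ be a minimal set containing none. By Proposition~\ref{p:noncyclic} its leaves are planes and annuli, and by Proposition~\ref{p:cyclic} it is a funnel. If $\La\ne M$, then (c) holds. If $\La=M$, then (b) holds by Proposition~\ref{p:anosov}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:minimal}]
Case (c) of Theorem~\ref{t:main} is excluded by minimality. In case (b), $M$ carries an Anosov flow, $T\FF$ has a nowhere vanishing section, and all leaves are planes or annuli.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:flows}]
By Theorem~\ref{t:quoted} and~\cite{KR2}, under either hypothesis $\Phi$ is transverse to a $C^{\infty,0}$ foliation $\FF$. Contracting the invariant volume form with the generator of $\Phi$ gives a closed 2--form which is positive on $T\FF$. This form is exact, since the manifold is a rational homology sphere. An invariant transverse measure would define a closed current taking a positive value on it, so there is no such measure.

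Thus Theorem~\ref{t:main} applies. Either $\FF$ contains a funnel, or it is smoothable. In the latter case, every sufficiently close smooth approximation of $\FF$ is transverse to $\Phi$.
\end{proof}

\begin{thebibliography}{MMV}

\bibitem[Bo]{Bo} J.~Bowden, \emph{Approximating $C^0$--foliations by contact structures}, Geom. Funct. Anal. 26 (2016).

\bibitem[BNR]{BNR} M.~Brittenham, R.~Naimi, R.~Roberts, \emph{Graph manifolds and taut foliations}, J. Differential Geom. 45 (1997).

\bibitem[BIP]{BIP} D.~Burago, S.~Ivanov, L.~Polterovich, \emph{Conjugation--invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).

\bibitem[Cal]{Cal} D.~Calegari, \emph{Leafwise smoothing laminations}, Algebr. Geom. Topol. 1 (2001).

\bibitem[CD]{CD} D.~Calegari, N.~Dunfield, \emph{Laminations and groups of homeomorphisms of the circle}, Invent. Math. 152 (2003).

\bibitem[Can]{Can} A.~Candel, \emph{Uniformization of surface laminations}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993).

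\bibitem[CF]{CF} A.~Chanda, S.~Fenley, \emph{Leafwise quasigeodesic foliations in dimension three and the funnel property}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem[EHN]{EHN} D.~Eisenbud, U.~Hirsch, W.~Neumann, \emph{Transverse foliations of Seifert bundles and self--homeomorphism of the circle}, Comment. Math. Helv. 56 (1981).

\bibitem[ET]{ET} Y.~Eliashberg, W.~Thurston, \emph{Confoliations}, University Lecture Series 13, Amer. Math. Soc. (1998).

\bibitem[Ga]{Ga} D.~Gabai, \emph{Foliations and the topology of 3--manifolds}, J. Differential Geom. 18 (1983).

\bibitem[Gh]{Gh} \'E.~Ghys, \emph{Rigidit\'e diff\'erentiable des groupes fuchsiens}, Publ. Math. IH\'ES 78 (1993).

\bibitem[IM]{IM} T.~Inaba, S.~Matsumoto, \emph{Nonsingular expansive flows on 3--manifolds and foliations with circle prong singularities}, Japan. J. Math. 16 (1990).

\bibitem[JN]{JN} M.~Jankins, W.~Neumann, \emph{Rotation numbers of products of circle homeomorphisms}, Math. Ann. 271 (1985).

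\bibitem[KR1]{KR1} W.~Kazez, R.~Roberts, \emph{$C^0$ approximations of foliations}, Geom. Topol. 21 (2017).

\bibitem[KR2]{KR2} W.~Kazez, R.~Roberts, \emph{$C^{1,0}$ foliation theory}, Algebr. Geom. Topol. 19 (2019).

\bibitem[Li]{Li} T.~Li, \emph{Laminar branched surfaces in 3--manifolds}, Geom. Topol. 6 (2002).

\bibitem[LM]{LM} P.~Lisca, G.~Mati\'c, \emph{Transverse contact structures on Seifert 3--manifolds}, Algebr. Geom. Topol. 4 (2004), 1125--1144.

\bibitem[MW]{MW} K.~Mann, M.~Wolff, \emph{Rigidity and geometricity for surface group actions on the circle}, Geom. Topol. 28 (2024), 2345--2398.

\bibitem[MMV]{MMV} M.~Mart\'inez, S.~Matsumoto, A.~Verjovsky, \emph{Horocycle flows for laminations by hyperbolic Riemann surfaces and Hedlund's theorem}, J. Mod. Dyn. 10 (2016).

\bibitem[Ma1]{Ma1} T.~Massoni, \emph{Taut foliations and contact pairs in dimension three}, preprint (2024).

\bibitem[Ma2]{Ma2} T.~Massoni, \emph{Taut foliations through a contact lens}, arXiv:2608.29989.

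\bibitem[Na]{Na} R.~Naimi, \emph{Foliations transverse to fibers of Seifert manifolds}, Comment. Math. Helv. 69 (1994).

\bibitem[Pa]{Pa} M.~Paternain, \emph{Expansive flows and the fundamental group}, Bol. Soc. Brasil. Mat. 24 (1993).

\bibitem[Ro]{Ro} R.~Roberts, \emph{Taut foliations in punctured surface bundles, I}, Proc. London Math. Soc. 82 (2001).

\bibitem[Sa]{Sa} R.~Sacksteder, \emph{Foliations and pseudogroups}, Amer. J. Math. 87 (1965).

\bibitem[Sh]{Sh} M.~Shannon, \emph{Hyperbolic models of transitive topological Anosov flows in dimension three}, arXiv:2108.12000.

\bibitem[Th]{Th} W.~Thurston, \emph{A local construction of foliations for three--manifolds}, Proc. Sympos. Pure Math. 27 (1975).

\bibitem[Ts]{Ts} T.~Tsuboi, \emph{On the uniform perfectness of diffeomorphism groups}, Adv. Stud. Pure Math. 52 (2008).

\end{thebibliography}

\end{document}
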